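\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{fact}{Fact}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\hat{\mathbb{C}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Conformal matings and harmonic measure on the boundary of the Mandelbrot set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider pairs of quadratic polynomials whose parameters are drawn independently from the harmonic measure on the boundary of the Mandelbrot set. Their Julia sets are dendrites in which the critical orbits are dense. We prove that the mating conjecture of Douady and Hubbard holds for almost every such pair in an open and dense subset of the pairs from non-conjugate limbs. The mating is a Collet--Eckmann map with empty Fatou set. It is a quotient of the angle doubling by a H\"older Peano curve, and it is the limit of the hyperbolic matings of nearby parameters. We also prove the conjecture for any fixed polynomial with a periodic critical point, for instance the airplane, and almost every partner from an open and dense set.

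The proof rests on a stability property of Thurston's iteration which holds with no assumption on the critical orbits. Whether the open sets have full measure is not decided.
\end{abstract}

\section{Introduction}
A long-standing problem in holomorphic dynamics is to decide when two polynomials can be glued along their Julia sets to form a rational map. A.~Douady and J.~H.~Hubbard observed that many quadratic rational maps arise in this way and called the operation mating~\cite{dou}. Put $f_c(z)=z^2+c$. The quadratic mating conjecture predicts that $f_{c_1}$ and $f_{c_2}$, with connected and locally connected Julia sets, can be mated unless $c_1$ and $c_2$ lie in complex conjugate limbs of the Mandelbrot set $\M$, see~\cite{mil,yz,quest}. For postcritically finite polynomials this is a theorem. Little is known when both critical points are recurrent.

The harmonic measure $\omega$ on $\partial\M$ is the distribution of the landing point of a parameter ray with a uniformly chosen angle. J.~Graczyk and G.~\'Swi\c{a}tek~\cite{gs1} and S.~Smirnov~\cite{smi} proved that an $\omega$-typical polynomial satisfies the {\em Collet--Eckmann condition}: the derivatives of the iterates grow exponentially at every critical value in the Julia set. In~\cite{gs2}, Graczyk and \'Swi\c{a}tek show that the similarity between $\M$ and the Julia set at a typical parameter is conformal with a H\"older error, and that its derivative is given by the transversality function. So one typical polynomial is well understood. The subject of this paper is the rational map which two of them should define.

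\subsection{Conformal matings}
Let $c=(c_1,c_2)\in\C^2$. Compactify two copies of $\C$ by circles at infinity and glue these circles, the angle $t$ of the first to the angle $-t$ of the second. The result is an oriented sphere $S$ with an equator $\T=\mathbb{R}/\mathbb{Z}$. The {\em formal mating} $F=F_c:S\to S$ equals $f_{c_i}$ on the $i$-th hemisphere and $t\mapsto 2t$ on $\T$.

Suppose that both Julia sets are connected and locally connected. The external ray of angle $t$ of $f_{c_1}$ and that of angle $-t$ of $f_{c_2}$ form, with their endpoints, a closed arc $\ell_t\subset S$. The {\em ray classes} are the classes of the smallest equivalence relation on $S$ which collapses every $\ell_t$.

\begin{defi}
The pair $c$ is {\em conformally matable} if there are a quadratic rational map $R$ and a continuous map $h:S\to\Ch$ such that
\begin{itemize}
\item $h\circ F=R\circ h$ and the fibers of $h$ are exactly the ray classes,
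\item $h$ is a uniform limit of orientation preserving homeomorphisms and is holomorphic on the interior of both filled Julia sets.
\end{itemize}
We call $R$ the {\em mating} of $c$.
\end{defi}

A {\em center} is a parameter whose critical point is periodic. The next result is due to M.~Rees, Tan Lei and M.~Shishikura~\cite{rees,tan,shi}.

\begin{fact}\label{fa:rst}
Postcritically finite parameters from non-conjugate limbs are conformally matable. If both are centers, the formal mating is Thurston equivalent to the mating.
\end{fact}

The conjecture has since been proved for geometrically finite polynomials by P.~Ha\"{\i}ssinsky and Tan Lei~\cite{ht}, and for two Siegel polynomials of bounded type by M.~Yampolsky and S.~Zakeri~\cite{yz}. M.~Aspenberg and Yampolsky~\cite{ay} mated the basilica $z^2-1$ with non-renormalizable polynomials, see also D.~Dudko~\cite{dud}. In the last two results the rational map is located by means of puzzles made of chains of Fatou components. Two dendrites offer no such structure. Nor can one simply pass to the limit in Fact~\ref{fa:rst}, since A.~Epstein showed that mating is discontinuous, see~\cite{quest}. We are not aware of an earlier matable pair of dendrites with recurrent critical points.

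\subsection{Typical pairs}
Let $\A\subset\partial\M\times\partial\M$ be the set of pairs which lie in open wakes of the main cardioid with rotation numbers $p/q$ and $p'/q'$, where $p/q+p'/q'\neq1$. Up to a null set of $\omega\otimes\omega$, these are all pairs from non-conjugate limbs.

\begin{theo}\label{theo:main}
There is an open set $\U\subset\C^2$ such that $\U\cap\A$ is dense in $\A$ and $\omega\otimes\omega$-almost every $c\in\U$ is conformally matable. For almost every $c\in\U$ the following also holds.
\begin{description}
\item[{\rm (i)}] The mating $R_c$ is unique up to M\"obius conjugacy. It is a Collet--Eckmann map and its Julia set is $\Ch$.
\item[{\rm (ii)}] The curve $\gamma=h|_{\T}$ is H\"older continuous, onto, and has fibers of bounded cardinality. It sends the Lebesgue measure to the measure of maximal entropy of $R_c$, and both critical orbits of $R_c$ are equidistributed with respect to that measure.
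\item[{\rm (iii)}] If pairs of centers converge to $c$, their matings converge to $R_c$ in the moduli space.
\end{description}
\end{theo}

The support of $\omega$ is all of $\partial\M$. Hence conformally matable pairs have positive measure in every non-empty open subset of $\A$.

\paragraph{Distribution of hyperbolic matings.}
The $2^{n-1}$ centers with period dividing $n$ equidistribute towards $\omega$, by a theorem of G.~Levin~\cite{lev}. Together with the almost everywhere continuity (iii), this gives a limit law for their matings.

\begin{coro}
Let $\chi$ be continuous with compact support in $\U$, and let $\varphi$ be bounded and continuous on the moduli space of quadratic rational maps. Then
\[
\lim_{n,m\to\infty}\frac{1}{2^{n+m-2}}\sum_c\chi(c)\,\varphi(R_c)=\int\chi(c)\,\varphi(R_c)\,d(\omega\otimes\omega)(c),
\]
where the sum is over pairs of centers with periods dividing $n$ and $m$.
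\end{coro}

\subsection{Matings with hyperbolic polynomials}
The method does not depend on how the Fatou components touch. So it also applies to polynomials, such as the airplane, whose Fatou components have disjoint closures.

\begin{theo}\label{theo:hyp}
Let $c_2\ne0$ be a center. There is an open and dense subset of the part of $\partial\M$ outside the limb conjugate to that of $c_2$, in which $\omega$-almost every $c_1$ is conformally matable with $c_2$. The mating is a Collet--Eckmann map, unique up to M\"obius conjugacy.
\end{theo}

\subsection{The method and its limits}
Thurston's iteration produces homeomorphisms $h_s:S\to\Ch$ and rational maps $R_s$ with $h_s\circ F=R_s\circ h_{s+1}$. If the critical orbits are infinite, one meets a circular difficulty. To control $h_s$ one needs expansion along the critical orbits of the maps $R_s$. To read this expansion from the external angles one needs control of $h_s$.

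We break the circle near a dense set of Misiurewicz pairs $c^*$. Proposition~\ref{prop:trap} shows that for {\em all} $c$ near $c^*$ the iteration stays forever at a small uniform distance from the semiconjugacy of $c^*$. Thurston's contraction at $c^*$ plays here the role which the non-vanishing of the transversality function plays in~\cite{gs2}. The critical orbits then follow, within a fixed error, two sequences that depend only on the external angles. Recurrence becomes a question about independent binary digits, and this coarse information suffices for exponential shrinking.

The lifting of isotopies comes from~\cite{dh,shi}, and its continuous time version is known as slow mating~\cite{bek}. Bound periods go back to M.~Benedicks and L.~Carleson~\cite{bc}. The count of critical times is in the spirit of F.~Przytycki and S.~Rohde~\cite{pr1}, and the reduction to symbolic recurrence is in the spirit of~\cite{smi}.

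Theorems~\ref{theo:main} and~\ref{theo:hyp} fall short of the almost sure form of the conjecture. The neighborhoods of the pairs $c^*$ are found by compactness, and we do not know whether their union has full measure in $\A$.

\section{Constructions}
\subsection{Preliminaries}
The following notation is used throughout.
\begin{itemize}
\item Distances, balls $B(z,r)$ and derivatives on $\Ch$ are spherical. For maps into $\Ch$, $\|g-\tilde g\|$ is the uniform distance.
\item A {\em pull-back of order $n$} of a set $X$ under $R$ is a connected component of $R^{-n}(X)$.
\item The critical points of $F$ are the origins $o_1,o_2$ of the hemispheres, and $v_i=F(o_i)$. The deck involution of $F$ is written $x\mapsto-x$. On $\T$ it is $t\mapsto t+1/2$. The map $F_c$ depends continuously on $c$ in the uniform topology.
\item An {\em even map} is a quadratic rational map with $R(-z)=R(z)$. Its critical points are $\xi_1=0$ and $\xi_2=\infty$. It is determined by $R(0)$, $R(\infty)$, $R(1)$, which can be any three distinct points.
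\end{itemize}

We use four more known results. The first is from~\cite{gs1,smi,grsm}.

\begin{fact}\label{fa:typ}
For almost every angle $\vartheta$ the parameter ray of angle $\vartheta$ lands at a point $c$. The filled Julia set of $f_c$ is locally connected and has empty interior, and the dynamical ray of angle $\vartheta$ lands at $c$.
\end{fact}

If $c_1,c_2$ have angles $\vartheta_1,\vartheta_2$, we put $\theta_1=\vartheta_1$ and $\theta_2=-\vartheta_2$. For a typical pair, $v_i\in\ell_{\theta_i}$ and every point of $S$ lies on some $\ell_t$.

\begin{fact}[Thurston, see~\cite{dh}]\label{fa:thu}
Let a branched covering of the sphere have a finite postcritical set $P$ with at least five points, and suppose that it is Thurston equivalent to a rational map. Then the iterates of its pull-back map on the Teichm\"uller space of the sphere marked by $P$ converge to the unique fixed point, uniformly on compact sets.
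\end{fact}

\begin{fact}[\cite{hd}]\label{fa:iso}
Let $\Sigma$ be a compact surface with a metric. For every $\epsilon>0$ there is $\eta>0$ with the following property. Every homeomorphism of $\Sigma$ which fixes $\partial\Sigma$ pointwise and is $\eta$-close to the identity is isotopic to the identity, relative to $\partial\Sigma$, through homeomorphisms $\epsilon$-close to it.
\end{fact}

\begin{fact}[\cite{pr2,hai}]\label{fa:rig}
Let $R$ be a Collet--Eckmann rational map which is not a Latt\`es map. An orientation preserving homeomorphism of $\Ch$ which conjugates $R$ to a rational map and is conformal on the Fatou set is a M\"obius transformation.
\end{fact}

\begin{lem}\label{lem:count}
Let $R$ be even and let $\gamma:\T\to\Ch$ be continuous, with $R(\gamma(t))=\gamma(2t)$ and $\gamma(t+1/2)=-\gamma(t)$. Then the points $\gamma(t+j2^{-n})$, $0\le j<2^n$, are the solutions of $R^n(z)=\gamma(2^nt)$, listed with multiplicity. If $R^n$ takes every value at most $D$ times on a Borel set $W$, counting multiplicity, then $\gamma^{-1}(W)$ has Lebesgue measure at most $D2^{-n}$.
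\end{lem}
\begin{proof}
For $n=1$ the solutions are $\pm\gamma(t)$, and the general case follows by induction. So at most $D$ of the points $t+j2^{-n}$ lie in $\gamma^{-1}(W)$. Now integrate over $t$.
\end{proof}

\subsection{Base pairs}
\begin{defi}
A {\em base pair} is a pair $c^*\in\A$ of landing points of parameter rays whose angles, in lowest terms, have the same denominator $2^k$, $k\ge5$.
\end{defi}

Base pairs are dense in $\A$. Indeed, let $\beta_c$ be the fixed point of angle $0$. Take a small disk meeting $\partial\M$ on which the four points of $f_c^{-2}(-\beta_c)$ are distinct and move holomorphically. No subsequence of the functions $c\mapsto f_c^n(c)$ is normal there. By Montel's theorem, for every large $n$ there is $c$ in the disk for which $f^n_c(c)$ is one of these four points. Such a $c$ is the landing point of a ray with denominator $2^{n+3}$, see~\cite{orsay}.

From now on a base pair $c^*$ is fixed. Let $F_*$ be its formal mating, let $R_*$ and $h_*$ be given by Fact~\ref{fa:rst}, and put $\gamma_*=h_*|_\T$.

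\begin{lem}\label{lem:base}
After a M\"obius change of coordinates, $R_*$ is even, $h_*(-x)=-h_*(x)$, $h_*(o_i)=\xi_i$ and $h_*(F_*o_1)=1$. The orbits of the critical values of $R_*$ avoid the critical points and land on a repelling fixed point. They contain at least five points. Every fiber of $\gamma_*$ has Lebesgue measure zero.
\end{lem}
\begin{proof}
Let $t$ be dyadic with denominator at most $2^k$. Precritical points of the two polynomials have angles with larger denominators, and only one ray lands at $\beta$. So no other ray lands at an endpoint of $\ell_t$, and $\ell_t$ is a whole ray class, which contains neither $o_1$ nor $o_2$. The critical values of $F_*$ lie on two such arcs. These arcs are different, since $c_2^*\ne\overline{c_1^*}$.

The $F_*$-preimage of the class of $F_*x$ is the union of the classes of $x$ and $-x$. Hence $h_*(x)$ and $h_*(-x)$ are the preimages of $h_*(F_*x)$ under $R_*$. In particular $h_*(o_1)$ and $h_*(o_2)$ are the critical points of $R_*$, and the normalization is possible. Each critical value has an orbit of $k+1$ points, which avoids the critical points and ends at $\gamma_*(0)$. A postcritically finite map without periodic critical points has only repelling cycles.

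Finally, the local degrees of all iterates of $R_*$ are at most $2$. Lemma~\ref{lem:count}, applied to a single point, gives the last claim.
\end{proof}

The map $R_*$ expands its orbifold metric. So there is $\rho_*>0$ such that
\begin{equation}\label{equ:shrink0}
\sup\{\diam W:\ W\mbox{ is a pull-back of order $n$ under $R_*$ of a ball of radius }\rho_*\}\longrightarrow 0
\end{equation}
as $n\to\infty$.

\subsection{Pull-back paths}
Let $c$ be close to $c^*$ and $F=F_c$. An orientation preserving homeomorphism $g:S\to\Ch$ is {\em normalized} if $g(o_i)=\xi_i$ and $g(v_1)=1$. Let $M$ be the M\"obius map which sends $g(v_1)$, $g(v_2)$, $g(Fv_1)$ to $0$, $\infty$, $1$. Then $M\circ g\circ F$ is a double covering branched over $0$ and $\infty$. It is the square of a unique normalized homeomorphism $\hat g$, the {\em lift} of $g$. With the even map $R[g](z)=M^{-1}(z^2)$ we have
\[
g\circ F=R[g]\circ\hat g,\qquad \hat g(-x)=-\hat g(x).
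\]

\begin{lem}\label{lem:step}
Let $c^\nu\to c^*$, and let $g^\nu$ be normalized for $F_{c^\nu}$. If $g^\nu\to h_*$ uniformly, then $R[g^\nu]\to R_*$ and $\hat g^\nu\to h_*$ uniformly. For fixed $c$, the lift depends continuously on $g$.
\end{lem}
\begin{proof}
The three points which determine $M$ converge. So $R[g^\nu]\to R_*$ and $(\hat g^\nu)^2\to h_*^2$ uniformly. Consider $E=h_*^{-1}(\{\epsilon\le|z|\le1/\epsilon\})$. This set is connected, because the fibers of $h_*$ are. For large $\nu$ the quotient $\hat g^\nu/h_*$ is close to $\pm1$ on $E$, and it is close to $1$ at $v_1$. So it is close to $1$ on all of $E$. Outside $E$ both maps are near $0$, or both are near $\infty$. The same argument proves the last claim.
\end{proof}

\begin{defi}
A {\em pull-back path} for $c$ is a continuous path $(h_s)_{s\ge0}$ of normalized homeomorphisms with $h_{s+1}=\hat h_s$. We write $R_s=R[h_s]$.
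\end{defi}

For all integers $m\ge 1$ and all $s\ge m$,
\begin{equation}\label{equ:path}
R_{s-m}\circ\dots\circ R_{s-1}\circ h_s=h_{s-m}\circ F^m .
\end{equation}

\begin{lem}\label{lem:start}
If $c^\nu\to c^*$, there are pull-back paths $h^\nu_s$ for $c^\nu$ such that, for every finite $T$, $\sup_{s\le T}\|h_s^\nu-h_*\|\to0$.
\end{lem}
\begin{proof}
Choose normalized homeomorphisms $h_0^\nu\to h_*$ and let $h_1^\nu$ be their lifts. By Lemma~\ref{lem:step}, $h^\nu_1\circ(h^\nu_0)^{-1}$ tends to the identity. Fact~\ref{fa:iso} joins $h^\nu_0$ to $h^\nu_1$ by isotopies which tend uniformly to $h_*$. We normalize them by M\"obius maps close to the identity, extend them to $s>1$ by lifting, and apply Lemma~\ref{lem:step} finitely many times.
\end{proof}

\subsection{Trapping}
The limit of the critical orbits of $F_c$, as $c\to c^*$, is a pair of infinite sequences. We first show that this unrolled system has no small perturbation with an infinite past.

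\begin{lem}\label{lem:rigid}
There is $\delta_0>0$ with the following property. Let points $z^i_j(n)$, $i=1,2$, $j\ge0$, $n\le0$, satisfy
\[
z^i_0(n)=\xi_i,\qquad z^1_1(n)=1,\qquad \dist\bigl(z^i_j(n),R_*^j\xi_i\bigr)\le\delta_0 .
\]
Let $Q_n$ be the even map which sends $0,\infty,1$ to $1,\ z^2_1(n),\ z^1_2(n)$. If $Q_n(z^i_j(n+1))=z^i_{j+1}(n)$ for all $n<0$, then $z^i_j(n)=R^j_*\xi_i$ for all indices.
\end{lem}
\begin{proof}
Let $P$ be the postcritical set of $R_*$. If $\delta_0$ is small, every $Q_n$ is close to $R_*$. It is then injective on the closed $\delta_0$-ball around each point of $P$, and uniformly expanding on the ball around the fixed point of $P$.

Suppose that $R_*^j\xi_i=R_*^{j'}\xi_{i'}\in P$. We claim that $z^i_j(n)=z^{i'}_{j'}(n)$. If the common point is the fixed point, both points have arbitrarily long images under $Q_{n-1},Q_{n-2},\dots$ inside the ball of expansion, so they coincide. The other cases follow by injectivity and induction on the time needed to reach the fixed point.

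Thus $z(n)$ is a configuration of the finite set $Z=P\cup\{0,\infty\}$, close to the inclusion and normalized at $0,\infty,1$. Such configurations are local coordinates near the base point of the Teichm\"uller space of $(\Ch,Z)$. In these coordinates the hypothesis says that $z(n+1)=\sigma(z(n))$, where $\sigma$ is the pull-back map of $R_*$. Since $Z\subset R_*^{-1}(P)$, the map $\sigma$ factors through the Teichm\"uller space of $(\Ch,P)$. By Fact~\ref{fa:thu}, $\sigma^L$ converges to the base point uniformly on compact sets. Now let $L\to\infty$ in $z(n)=\sigma^L(z(n-L))$.
\end{proof}

\begin{prop}\label{prop:trap}
For every $\delta>0$ there is a neighborhood of $c^*$ in $\C^2$ in which every pair has a pull-back path with
\[
\|h_s-h_*\|<\delta\qquad\mbox{for all } s\ge0 .
\]
\end{prop}
\begin{proof}
We may assume that $\delta<\min(\delta_0,\rho_*/2)$. Suppose that pairs $c^\nu\to c^*$ have no such path. Put $F_\nu=F_{c^\nu}$ and take the paths of Lemma~\ref{lem:start}. Let $s_\nu$ be the first time at which $\|h^\nu_s-h_*\|=\delta$. Then $s_\nu\to\infty$.

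\medskip\noindent{\bf Step I.} {\em We have $\sup_{s\le s_\nu}\|R^\nu_s-R_*\|\to0$.}

Take any times $t_\nu\le s_\nu$. Along a bounded subsequence, $R^\nu_{t_\nu}\to R_*$ by Lemma~\ref{lem:start}. If $t_\nu\to\infty$, pass to a subsequence along which all the limits
\[
z^i_j(n)=\lim_\nu h^\nu_{t_\nu+n}(F_\nu^jo_i),\qquad j\geq 0,\quad n\le0,
\]
exist. Since $h_*(F^j_\nu o_i)\to R^j_*\xi_i$, they satisfy the hypotheses of Lemma~\ref{lem:rigid}. Hence $R^\nu_{t_\nu}\to R_*$ in this case too.

\medskip\noindent{\bf Step II.} {\em The tracks are short.}

By (\ref{equ:shrink0}) there is $m$ such that the pull-backs of order $m$ of balls of radius $2\delta$ under $R_*$ have diameter less than $\delta/2$. For $x\in S$ consider the connected set
\[
Y=\{h^\nu_s(x):\ m\le s\le s_\nu\}.
\]
By (\ref{equ:path}) and Step~I, $R_*^m(h^\nu_s(x))$ is within $o(1)$ of $h^\nu_{s-m}(F_\nu^mx)$, uniformly in $x$ and $s$. The last point is within $\delta+o(1)$ of $h_*(F_*^mx)$. So for large $\nu$ we have $R_*^m(Y)\subset B(h_*(F_*^mx),2\delta)$, and $\diam Y<\delta/2$ for every $x$. Since $h^\nu_m\to h_*$, this contradicts the choice of $s_\nu$.
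\end{proof}

\begin{lem}\label{lem:rays}
Let $\delta>0$. If $c$ is close enough to $c^*$ and both Julia sets are connected and locally connected, then for every $t\in\T$ and every point $x$ of the arc $\ell_t$ of $F_c$,
\[
\dist(h_*(x),\gamma_*(t))\le\delta .
\]
\end{lem}
\begin{proof}
Assume $\delta<\rho_*/2$ and take $m$ as in Step~II above. Let $\ell^\epsilon_t$ be the subarc of $\ell_t$ between the equipotentials of level $\epsilon$ in the two hemispheres. Consider the statement that $h_*(\ell^\epsilon_t)\subset B(\gamma_*(t),\delta)$ for all $t$.

It holds for $\epsilon=1$ and $c$ near $c^*$, because $\ell^1_t$ depends continuously on $c$, uniformly in $t$, and $h_*$ collapses the arcs of $F_*$. We may also assume that $\|h_*\circ F^m-R_*^m\circ h_*\|<\delta$. If the statement holds for $\epsilon$, then $R^m_*$ maps the connected set $h_*(\ell_t^{\epsilon/2^m})$ into $B(\gamma_*(2^mt),2\delta)$. That set contains $\gamma_*(t)$ and has diameter less than $\delta/2$. So the statement holds for $\epsilon/2^m$. Induction and a passage to the closure complete the proof.
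\end{proof}

\section{Metric estimates}
\subsection{Choice of scales}\label{sec:scales}
All constants in this subsection depend only on the base pair.

\paragraph{The large scale.}
The fibers of $\gamma_*$ are compact sets of measure zero. By compactness of $\Ch$, there are $r_*\in(0,\rho_*)$ and $q\ge1$ such that for every $z\in\Ch$
\begin{equation}\label{equ:half}
\gamma_*^{-1}(B(z,2r_*))\mbox{ meets at most half of the dyadic intervals of length }2^{-q}.
\end{equation}
We take $r_*$ so small that distinct points of the critical orbits of $R_*$ are more than $4r_*$ apart. Fix $l_0\ge2$ such that $\gamma_*$ maps arcs of length $2^{-l_0}$ to sets of diameter less than $r_*$.

\paragraph{The intermediate scale.}
By (\ref{equ:shrink0}) there is $r<r_*/10$ such that all pull-backs under $R_*$ of balls of radius $2r$ have diameter less than $r_*/4$. Next, there is $m\ge l_0$ such that the pull-backs of order $m$ of balls of radius $r_*$ have diameter less than $r/2$. Let $\N$ be a compact neighborhood of $R_*$ among even maps such that $\|R^j-R_*^j\|<r$ for $R\in\N$ and $j\le m$. In particular,
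\begin{equation}\label{equ:early}
\dist(R^l\xi_i,\xi_{i'})>r_*\qquad\mbox{for } R\in\N,\quad 1\le l<l_0,\quad i,i'\in\{1,2\}.
\end{equation}

\begin{lem}\label{lem:small}
Let $R\in\N$. Every pull-back under $R$ of a ball of radius $r$ is a topological disk of diameter less than $r_*/4$. If its order is at least $m$, its diameter is less than $r/2$.
\end{lem}
\begin{proof}
A pull-back of order $j\le m$ lies in a pull-back under $R_*$ of a ball of radius $2r$. Similarly, a pull-back of order $m$ of a set of diameter less than $r_*/4$ lies in a pull-back of order $m$ under $R_*$ of a ball of radius $r_*$. Both bounds follow by induction on the order. Sets of this size contain at most one critical value, so all the pull-backs are disks.
\end{proof}

\paragraph{The small scale.}
Finally we fix $\delta<r/10$ and a neighborhood $U=U(c^*)$, contained in the product of the two wakes of $c^*$. We require that Proposition~\ref{prop:trap} and Lemma~\ref{lem:rays} hold in $U$ with this $\delta$, and that $R[g]\in\N$ whenever $c\in U$ and $\|g-h_*\|<\delta$.

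\subsection{Bound periods}
To a pair of angles $\theta=(\theta_1,\theta_2)$ we attach the two sequences
\[
w^i_0=\xi_i,\qquad w^i_j=\gamma_*(2^{j-1}\theta_i),\quad j\ge1 .
\]
They will approximate the critical orbits of the mating, but their definition does not refer to it.

\begin{defi}
Let $l\ge l_0$. An interval of integers $[l,l+T)$ is a {\em bound period of $w^i$ with label $i'$} if
\[
\dist(w^i_{l+j},w^{i'}_j)<r_*\qquad\mbox{for }0\le j<T .
\]
Let $T_i(l)\in[0,\infty]$ be the supremum of the lengths of the bound periods which start at $l$. Given $T_0$, let $\B_i$ be the union of the bound periods of $w^i$ of length at least $T_0$.
\end{defi}

\begin{prop}\label{prop:bound}
There is $T_0$ such that for almost every $\theta\in\T^2$ and $i=1,2$:
\begin{description}
\item[{\rm (a)}] the upper density of $\B_i$ is at most $1/20$,
\item[{\rm (b)}] there is $C=C(\theta)$ with $T_i(l)\le C\log l$ for all $l\ge l_0$.
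\end{description}
\end{prop}
\begin{proof}
Number the binary digits of $\theta_1$ and $\theta_2$ from $1$. Let $\mathcal F_n$ be the $\sigma$-algebra generated by the digits of both angles with index less than $n$.

Suppose that $n=l+j$ with $l\ge l_0$. The point $w^{i'}_j$ lies within $r_*$ of an $\mathcal F_n$-measurable point $z$. For $j=0$ this is clear, and for $j\ge1$ we use the digits $j,\dots,j+l_0-1$ of $\theta_{i'}$. If $\dist(w^i_n,w^{i'}_j)<r_*$, then $\gamma_*(2^{n-1}\theta_i)\in B(z,2r_*)$. By (\ref{equ:half}), the digits $n,\dots,n+q-1$ of $\theta_i$ must then form a block from an $\mathcal F_n$-measurable list containing at most half of all blocks. This last event is $\mathcal F_{n+q}$-measurable and has conditional probability at most $1/2$ given $\mathcal F_n$.

Now fix disjoint labeled intervals of lengths $T_1',\dots,T_p'$, all starting at or after $l_0$. We apply the above successively to the multiples of $q$ in their union. The probability that all of them are bound periods of $w^i$ with the given labels is at most
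\begin{equation}\label{equ:prob}
2^{-\sum_{u}(T'_u/q-1)} .
\end{equation}
With one interval we get that $T_i(l)\ge T$ has probability at most $2^{2-T/q}$. The Borel--Cantelli lemma gives (b).

Suppose that $\B_i$ has at least $n/20$ elements in $[0,n]$. They are covered by bound periods contained in $[0,n+T_0]$, each of length at least $T_0$. A minimal subcover splits into two families of disjoint intervals, and one of them has total length at least $n/40$. It consists of at most $n/T_0+2$ intervals. So the number of possible labeled families is $O(e^{\kappa n})$, where $\kappa\to0$ as $T_0\to\infty$. By (\ref{equ:prob}), each family has probability at most $2^{-(1/q-1/T_0)n/40}$. For large $T_0$ the total is exponentially small in $n$, and (a) follows from the Borel--Cantelli lemma.
\end{proof}

\subsection{Uniform shrinking}
For $R\in\N$, $x\in\Ch$ and $0\le j\le n$, let $W^n_j(x)$ be the pull-back of order $n-j$ of $B(R^nx,r)$ which contains $R^jx$.

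\begin{prop}\label{prop:shrink}
Suppose that $\theta$ satisfies {\rm (a)} and {\rm (b)} of Proposition~\ref{prop:bound}. Let $R\in\N$ be such that
\begin{equation}\label{equ:shadow}
\dist(R^j\xi_i,w^i_j)\le2\delta\qquad\mbox{for all } j\ge0,\quad i=1,2 .
\end{equation}
Then there are $D$, $C$ and $\lambda>1$ with the following properties.
\begin{description}
\item[{\rm (i)}] For all $x$ and $N$, at least half of the times $n\in[1,N]$ are such that $R^n$ has degree at most $2^D$ on $W^n_0(x)$.
\item[{\rm (ii)}] Every pull-back of order $N$ of a ball of radius $r$ has diameter at most $C\lambda^{-N}$.
\item[{\rm (iii)}] The Julia set of $R$ is $\Ch$ and $R$ is a Collet--Eckmann map.
\end{description}
\end{prop}

\begin{proof}
Choose $D\ge2T_0$ so that
\begin{equation}\label{equ:dens}
\#(\B_i\cap[0,n])\le n/10\qquad\mbox{for all } n\ge D,\quad i=1,2 .
\end{equation}

\medskip\noindent{\bf Step I.} {\em Critical times.}

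Fix $x$. If $\dist(R^sx,\xi_i)<r_*/4$, let $I_s$ be the maximal interval of integers starting at $s$ such that
\[
\dist(R^{s+j}x,R^j\xi_i)<r_*/4\qquad\mbox{whenever } s+j\in I_s ,
\]
and put $i(s)=i$. For all other $s$ let $I_s$ be empty. By Lemma~\ref{lem:small}, if $W^n_s(x)$ contains a critical point then $n\in I_s$. Call $n$ {\em bad} if it belongs to $I_s$ for more than $D$ values $s<n$. If $n$ is not bad, $R^n$ has degree at most $2^D$ on $W_0^n(x)$.

Suppose that $s<s'\le n$ and $n\in I_s\cap I_{s'}$. Put $l=s'-s$. Then $R^{l+j}\xi_{i(s)}$ and $R^j\xi_{i(s')}$ are less than $r_*/2$ apart for $0\le j\le n-s'$. By (\ref{equ:early}), $l\ge l_0$. By (\ref{equ:shadow}) and $4\delta<r_*/2$,
\begin{equation}\label{equ:overlap}
[\,s'-s,\ n-s\,]\mbox{ is a bound period of }w^{i(s)} .
\end{equation}

\medskip\noindent{\bf Step II.} {\em At most $3N/10$ times in $[1,N]$ are bad.}

Attach a bad time $n$ to the smallest $s$ with $n\in I_s$. The second smallest such value $s'$ satisfies $n-s'\ge D$. So $n-s>D$, and $n-s\in\B_{i(s)}$ by (\ref{equ:overlap}).

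Let $s_1<\dots<s_p$ be the values to which the bad times in $[1,N]$ are attached. Let $n_u$ be the last of these times attached to $s_u$, and put $L_u=n_u-s_u>D$. By (\ref{equ:dens}), at most $L_u/10$ of them are attached to $s_u$.

We claim that $L_u\le2(s_{u+1}-s_u)$ for $u<p$. Otherwise $s_{u+1}<n_u$. The time $n_{u+1}$ is not in $I_{s_u}$, so it is larger than $n_u$. Hence $n_u\in I_{s_u}\cap I_{s_{u+1}}$. By (\ref{equ:overlap}), $[s_{u+1}-s_u,L_u]$ is a bound period. Its length exceeds $L_u/2\ge T_0$, which contradicts (\ref{equ:dens}).

Since $L_p\le N$, we obtain $\sum L_u\le3N$. This proves Step~II and claim (i).

\medskip\noindent{\bf Step III.} {\em Proof of {\rm (ii)}.}

Every pull-back of order $N$ of a ball of radius $r$ has the form $W^N_0(x)$. By (i), there are at least $N/(2m)-2$ times $n\le N-m$, at mutual distances at least $m$, at which the degree is at most $2^D$. For such $n$, let $W'\subset W^n_0(x)$ be the pull-back of $B(R^nx,r/2)$ which contains $x$. The annulus $W_0^n(x)\setminus\overline{W'}$ has modulus at least $2^{-D}\mu_0$, where $\mu_0>0$ is the modulus of $B(z,r)\setminus\overline{B(z,r/2)}$. By Lemma~\ref{lem:small}, $W'$ contains $W^{n'}_0(x)$ for every $n'\ge n+m$. So these annuli are disjoint and nested, they lie in a disk of diameter less than $r_*/4$, and they surround $W^N_0(x)$. Gr\"otzsch's inequality gives (ii).

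\medskip\noindent{\bf Step IV.} {\em Proof of {\rm (iii)}.}

A point of the Fatou set would have a connected neighborhood whose images all have diameter less than $r$. This contradicts (ii).

Put $z_j=R^{j+1}\xi_i$ and let $\Lambda>1$ be a Lipschitz constant of $R$. For $\rho<r$ let $W_j\ni z_j$ be the pull-backs of $B(z_n,\rho)$. Suppose that $\xi_{i'}\in W_j$ for some $j<n$. Then $z_{j+u}$ and $R^u\xi_{i'}$ are less than $r_*/4$ apart for $0\le u\le n-j$, and less than $\rho$ apart for $u=n-j$. They remain less than $r$ apart for $\lfloor\log(r/\rho)/\log\Lambda\rfloor$ further steps. As in Step~I, it follows that $j+1\ge l_0$ and
\[
T_i(j+1)\ge\log(r/\rho)/\log\Lambda .
\]
By Proposition~\ref{prop:bound}(b), this is impossible if $\rho=n^{-C'}$ and $C'$ and $n$ are large. For this $\rho$ the map $R^n:W_0\to B(z_n,\rho)$ is univalent. The Schwarz lemma and (ii) give
\[
|(R^n)'(z_0)|\ge\mbox{const}\cdot n^{-C'}\lambda^n .\qedhere
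\]
\end{proof}

\section{The semiconjugacy}\label{sec:proof}
Let $\U$ be the union of the neighborhoods $U(c^*)$ over all base pairs. It is open, and $\U\cap\A$ is dense in $\A$. There are countably many base pairs, so it is enough to prove Theorem~\ref{theo:main} in one neighborhood $U$.

Let $c\in U$ be a pair whose angles satisfy Fact~\ref{fa:typ} and Proposition~\ref{prop:bound}, and put $F=F_c$. Centers accumulate at every point of $\partial\M$. Let $c^N\in U$ be any sequence of pairs of centers converging to $c$, with formal matings $F_N$. Let $h^N_s$ be the pull-back paths given by Proposition~\ref{prop:trap}.

\paragraph{Step I.} {\em The rational map.}

The postcritical set $P_N$ of $F_N$ is finite and contains $o_1$ and $o_2$. For large $N$ it has at least five points. In the Teichm\"uller space of $(S,P_N)$, the class of $h^N_{s+1}$ is the pull-back of the class of $h^N_s$. The classes with $0\le s\le1$ form a compact set. By Facts~\ref{fa:rst} and~\ref{fa:thu}, the class of $h^N_s$ tends to the fixed point as $s\to\infty$. The map $R^N_s$ depends continuously on this class, so it converges to a map $Q_N\in\N$, which is the mating of $c^N$.

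Pass to a subsequence along which $Q_N\to R\in\N$. Choose $s_N>N$ such that $\|R^N_s-Q_N\|\le1/N$ for $s\ge s_N-N$, and put $g^N_s=h^N_{s_N+s}$. By (\ref{equ:path}), for every fixed $n$,
\begin{equation}\label{equ:approx}
\sup_{s\ge0}\ \|R^n\circ g^N_s-g^N_{s-n}\circ F_N^n\|\longrightarrow0\qquad(N\to\infty).
\end{equation}
Apply this at the point $o_i$. Since $F_N\to F$ and $\|g^N_{-n}-h_*\|<\delta$, we get
\[
\dist(R^n\xi_i,h_*(F^no_i))\le\delta .
\]
For $n\ge1$ the point $F^no_i$ lies on $\ell_{2^{n-1}\theta_i}$. So Lemma~\ref{lem:rays} gives (\ref{equ:shadow}), and Proposition~\ref{prop:shrink} applies to $R$.

\paragraph{Step II.} {\em Convergence of the homeomorphisms.}

Fix $n$, and let $X\subset S$ be a connected set with $\diam h_*(F^nX)\le\delta$. Every sufficiently small disk has this property. The set
\[
Y_N=\{g^N_s(x):\ x\in X,\ 0\le s\le1\}
\]
is connected. By (\ref{equ:approx}), for all $N$ beyond a bound which depends only on $n$, the set $R^n(Y_N)$ lies in a ball of radius $3\delta<r$ centered at any given point of $h_*(F^nX)$. So $\diam Y_N\le C\lambda^{-n}$.

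As $n$ is arbitrary, the sequence $g^N_0$ is equicontinuous and $\|g^N_1-g^N_0\|\to0$. Along a further subsequence, both $g_0^N$ and $g_1^N$ converge uniformly to a map $h$. It satisfies
\[
h\circ F=R\circ h,\qquad h(-x)=-h(x),\qquad\|h-h_*\|\le\delta .
\]
A uniform limit of homeomorphisms of spheres is onto and has connected fibers. Indeed, two points of $h^{-1}(z)$ lie in the continua $(g^N_0)^{-1}(\overline{B(z,\epsilon)})$ for large $N$. A Hausdorff limit of these, as $N\to\infty$ and $\epsilon\to0$, is a continuum in $h^{-1}(z)$.

\paragraph{Step III.} {\em The map $h$ collapses every $\ell_t$.}

By Lemma~\ref{lem:rays}, the set $R^n(h(\ell_t))=h(\ell_{2^nt})$ lies within $2\delta$ of $\gamma_*(2^nt)$. So the connected set $h(\ell_t)$ has diameter at most $C\lambda^{-n}$ for every $n$.

\paragraph{Step IV.} {\em The fibers of $h$ are the ray classes.}

Put $\gamma=h|_\T$. Choose $\epsilon>0$ such that $\dist(\gamma(t),\gamma(t'))<r$ whenever $|t-t'|\le\epsilon$. Then for all $t$ and $n$,
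\begin{equation}\label{equ:arc}
\gamma\bigl([t-\epsilon2^{-n},t+\epsilon2^{-n}]\bigr)\subset W^n_0(\gamma(t)) .
\end{equation}
Let $t_1,\dots,t_p$ be distinct points of $\gamma^{-1}(z)$. By Proposition~\ref{prop:shrink}(i), there is an arbitrarily large $n$ such that $R^n$ has degree at most $2^D$ on $W^n_0(z)$. For large $n$ the arcs (\ref{equ:arc}) around $t_1,\dots,t_p$ are disjoint. Lemma~\ref{lem:count} gives $2p\epsilon2^{-n}\le2^{D-n}$, that is, $p\le2^{D-1}/\epsilon$.

Every point of $S$ lies on some $\ell_t$. So by Step~III each fiber of $h$ is a finite union of arcs $\ell_t$, and it contains every arc which it meets. It is connected, so any two of its arcs are joined by a chain of intersecting arcs. Hence it is exactly one ray class. The filled Julia sets have no interior, and therefore $c$ is conformally matable, with mating $R$.

\paragraph{Conclusion of the proof of Theorem~\ref{theo:main}.}
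The curve $\gamma$ is onto because $h$ is. It is H\"older continuous by (\ref{equ:arc}) and Proposition~\ref{prop:shrink}(ii), and its fibers were bounded in Step~IV. By Lemma~\ref{lem:count}, for continuous $\varphi$,
\[
\int_\T\varphi(\gamma(t))\,dt=\int_\T2^{-n}\sum_{R^nz=\gamma(t)}\varphi(z)\,dt .
\]
The map $R$ has no exceptional points. By the equidistribution of preimages~\cite{lyu}, the right-hand side tends to the integral of $\varphi$ against the measure of maximal entropy. We have $R^j\xi_i=\gamma(2^{j-1}\theta_i)$, and almost every $\theta_i$ is equidistributed under doubling. This proves (ii).

In particular $R$ is not a Latt\`es map. If $(\tilde R,\tilde h)$ is another mating of $c$, then $\tilde h\circ h^{-1}$ is an orientation preserving homeomorphism which conjugates $R$ to $\tilde R$. Proposition~\ref{prop:shrink}(iii) and Fact~\ref{fa:rig} now give (i).

Finally, the sequence $c^N$ was arbitrary, and we showed that every limit of its matings $Q_N\in\N$ is a mating of $c$. So (iii) follows from (i). \qed

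\section{Appendix}
\subsection{Proof of Theorem~\ref{theo:hyp}}
Now $c_2$ is a fixed center of period $p$, and only $c_1$ varies. We follow the proof of Theorem~\ref{theo:main} and give all the changes. Let $\Omega\subset S$ be the interior of the filled Julia set of $f_{c_2}$, and let $\Omega_0$ be the immediate basin of the cycle of $o_2$. On $\Omega$ the formal mating does not depend on $c_1$.

\paragraph{Base pairs and balls.}
A base pair is now $(c_1^*,c_2)$, where $c_1^*$ is outside the conjugate limb and has an angle with denominator $2^k$, $k\ge5$. These parameters are dense in the set in question. No two dyadic rays of $f_{c_2}$ land together. So Lemma~\ref{lem:base} holds with the same proof, except that $\xi_2$ is periodic and $h_*$ maps $\Omega$ conformally onto the Fatou set of $R_*$. The curve $\gamma_*$ lies in the Julia set, where the local degrees are at most~$2$.

Fix a union $V\subset\Omega_0$ of disjoint closed smooth disks around the points of the cycle, with $F(V)\subset\operatorname{int}V$. Put $A=h_*(V)$. All statements about pull-backs of balls are from now on made only for balls {\em centered outside $A$}. For these, (\ref{equ:shrink0}) holds. We take $r_*$ smaller than the distance from $\Ch\setminus A$ to the attracting cycle and smaller than the distance from $A$ to the Julia set of $R_*$. We take $\N$ so small that $R(A)\subset A$ for $R\in\N$. Then each pull-back of such a ball contains a point outside $A$. The proofs of Lemmas~\ref{lem:rays} and~\ref{lem:small} remain valid.

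\paragraph{Paths.}
We require that every $h_s$ be holomorphic on $\operatorname{int}V$. Lemma~\ref{lem:start} can be met under this condition. By the approximation theorem for monotone maps of surfaces~\cite{you}, $h_*$ is a uniform limit of homeomorphisms which agree with it on a fixed neighborhood of $V$. We obtain $h_0$ by normalizing one of them. Then $\phi=h_1\circ h_0^{-1}$ is close to the identity and holomorphic near $h_0(V)$. Join the identity to $\phi$ there by linear interpolation in charts, and extend by a smooth cut-off to a small isotopy $\phi_s$ of $\Ch$. The map $\phi_1^{-1}\circ\phi$ is the identity on $h_0(V)$, and Fact~\ref{fa:iso} applies to the complementary surface.

After lifting, $h_s$ is holomorphic on $F^{-n}(\operatorname{int}V)$ for $s\ge n$. These sets exhaust $\Omega$.

\begin{lem}\label{lem:bot}
Let $\delta$ be small. Consider paths $h^\nu_s$ and times $t_\nu\to\infty$ with $\|h^\nu_s-h_*\|\le\delta$ for $s\le t_\nu$. Suppose that $R^\nu_{t_\nu+n}\to R$ for every integer $n\le0$. Then $h^\nu_{t_\nu}$ converges, locally uniformly on $\Omega_0$, to a univalent map $\phi_R$ which depends only on $R$. Moreover $\phi_{R_*}=h_*$.
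\end{lem}
\begin{proof}
By normality, along a subsequence the maps $h^\nu_{t_\nu+n}$ converge on $\Omega_0$ to univalent maps $\phi_n$, $n\le0$. These are $\delta$-close to $h_*$, send $o_2$ to $\infty$, and satisfy $\phi_{n-1}\circ F=R\circ\phi_n$. So $\infty$ is a superattracting point of $R$ of period $p$.

In the B\"ottcher coordinates at $o_2$ and at $\infty$ we have $\phi_{n-p}(z^2)=\phi_n(z)^2$. Write $\phi_n(z)=\kappa_nze^{u_n(z)}$ with $u_n(0)=0$. Then $\kappa_{n-p}=\kappa_n^2$ and $u_{n-p}(z^2)=2u_n(z)$. All the $\kappa_n$ are close to $1$ when $\delta$ is small, so they all equal $1$. Each $u_n$ vanishes to infinite order, so $u_n=0$. Thus every $\phi_n$ is the identity in these coordinates. Analytic continuation and the functional equation determine it on $\Omega_0$.
\end{proof}

\paragraph{Trapping.}
In Lemma~\ref{lem:rigid} we add the hypothesis $z^2_{j+p}(n)=z^2_j(n)$, which holds in its application. The identification of coinciding points is then needed only along the first orbit, and the rest of the proof is unchanged. So Step~I of Proposition~\ref{prop:trap} holds. By Lemmas~\ref{lem:start} and~\ref{lem:bot}, it follows that $h^\nu_s\to h_*$ uniformly on a neighborhood of $V$, uniformly in $s\le s_\nu$.

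Step~II of that proof applies as it stands to points $x$ with $F_*^mx\notin V$. If $F_*^mx\in V$, then $R_*^m(Y)$ has diameter $o(1)$. Since $Y$ is connected and $m$ is fixed, so has $Y$. This proves Proposition~\ref{prop:trap} in the present setting.

\paragraph{Shrinking.}
Pull-backs of balls of radius $r$ centered outside $A$ do not contain $\xi_2$. We therefore use Propositions~\ref{prop:bound} and~\ref{prop:shrink} only with $i=i'=1$, with the single angle $\theta_1$, and for points $x$ with $R^Nx\notin A$. The proofs are the same. Claim (iii) of Proposition~\ref{prop:shrink} now says that every point whose orbit avoids $A$ is in the Julia set, and that derivatives grow exponentially along the orbit of $R(\xi_1)$. By (\ref{equ:shadow}), this orbit avoids $A$.

\paragraph{The semiconjugacy.}
In Section~\ref{sec:proof} we approximate only $c_1$ by centers. Step~I is unchanged. Step~II applies as it stands if $F^nX\not\subset V$. If $F^nX\subset V$, Lemma~\ref{lem:bot} shows that $g^N_{s-n}\to\phi_R$ near $V$, uniformly in $s\in[0,1]$. So $R^n(Y_N)$, and with it $Y_N$, is as small as we wish when $X$ is small and $N$ is large. We again obtain a limit $h$ with connected fibers.

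It equals $\phi_R$ on $\Omega_0$. By the equation $h\circ F=R\circ h$, it is holomorphic and locally non-constant on $\Omega$. A fiber which meets $\Omega$ is connected and has an isolated point, so it is a single point. The other fibers lie in $S\setminus\Omega$, which is the union of the arcs $\ell_t$. The curve $\gamma$ is $\delta$-close to $\gamma_*$ and therefore avoids $A$. So Steps~III and~IV apply to these fibers and show that they are the ray classes.

Thus $(c_1,c_2)$ is conformally matable. The mating $R$ is a Collet--Eckmann map, and its Fatou set is $h(\Omega)$. Uniqueness follows from Fact~\ref{fa:rig}. \qed

\end{document}
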